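\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\def\ep{\epsilon}

\newtheorem{df}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}

\title{Asymptotic stability of a vorticity front under large perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The shear flow $(|y|,0)$ is a steady solution of the Euler equations in the plane whose vorticity jumps across a line. Linear waves on this line have constant frequency, so they neither travel nor decay. We prove that the flow is nevertheless asymptotically stable: every localized perturbation with $|\omega|\le1$, however large or rough, tends to zero on every half-plane $\{x<R\}$. The momentum left in the half-plane decays like $t^{-1/4}$ up to logarithms, and this exponent is optimal for every perturbation with nonzero net area. The proof combines a normal form correction with a virial identity whose right-hand side is a nonlocal perimeter.
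\end{abstract}

\section{Introduction}

\subsection{Vorticity fronts.}
This paper is about the long time behavior of the incompressible Euler equations in the plane,
\begin{equation}\label{euler}
\omega_t+\nabla\cdot(u\omega)=0,\qquad \nabla\cdot u=0,\qquad \omega=\partial_xu_2-\partial_yu_1,
\end{equation}
around the steady vorticity front
\[
u_*=(|y|,0),\qquad \omega_*=-\sgn y .
\]
With $z=(x,y)$ and $z^\perp=(-y,x)$, we write
\begin{equation}\label{BS}
\omega=\omega_*+2\rho,\qquad u=u_*+v,\qquad
v(z)=\frac1\pi\int\frac{(z-\tilde z)^\perp}{|z-\tilde z|^2}\,\rho(\tilde z)\,d\tilde z .
\end{equation}
As long as the front is a smooth graph, $\omega=-\sgn(y-\eta(x,t))$, its motion is given by
\begin{equation}\label{front}
\eta_t=H\eta-\frac1{2\pi}\int\log\Big(1+\frac{(\eta(x)-\eta(\tilde x))^2}{(x-\tilde x)^2}\Big)\big(\eta_x(x)-\eta_x(\tilde x)\big)\,d\tilde x,
\end{equation}
see \cite{HS,HMSZ}. Here $H$ is the Hilbert transform, with symbol $-i\sgn\xi$. The linearized equation has the solution $\eta_0\cos t+H\eta_0\sin t$, which is periodic in time. Any decay must therefore be a nonlinear effect.

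Dritschel \cite{Dr1} observed numerically that even very shallow waves on a vorticity interface steepen and shed filaments, over and over. The onset of this process is described by a cubic equation, studied by Biello and Hunter \cite{BH} and by Constantin, Dritschel and Germain \cite{CDG}. Hunter, Moreno-Vasquez, Shu and Zhang \cite{HMSZ} justified the cubic approximation for slopes of size $\ep$ on the time scale $\ep^{-2}$. For longer times, conservation of momentum gives Lyapunov stability of monotone vorticity profiles \cite{Dr2,CJL}, but no convergence.

Equation \eqref{front} is the endpoint of the family of generalized SQG front equations. The other members are dispersive, and small localized perturbations of the flat front decay. This was proved by C\'ordoba, G\'omez-Serrano and Ionescu \cite{CGI}, by Hunter, Shu and Zhang \cite{HSZ1,HSZ2} and, at low regularity, by Ai and Avadanei \cite{AA}. As noted in \cite{AA}, the dispersive approach does not reach the Euler front, whose long time behavior has remained open.

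For smooth shear flows that are perturbed periodically in $x$, asymptotic stability under small Gevrey perturbations was proved by Bedrossian and Masmoudi \cite{BM}, Ionescu and Jia \cite{IJ} and Masmoudi and Zhao \cite{MZ}. Elgindi, Murray and Said \cite{EMS} obtained relaxation without smallness in a class of scale-invariant flows. The works closest to ours are those of Guo and Luo. In \cite{GL1} they proved asymptotic stability, in the sense of convergence on compact sets, for a class of shear flows without interior stagnation in an infinite channel. In \cite{GL2} they proved uniform decay of the velocity for nonnegative perturbations of Couette flow in the channel and in the plane. There the background shear carries the perturbation away, and the vorticity perturbation has to be small in $L^\infty$. A displacement of a front is never small in $L^\infty$, and the background shear does not move the linear waves.

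\subsection{The main theorem.}
We work with all vorticities between the two values of $\omega_*$.

\begin{df}\label{def}
A measurable function $\rho$ is admissible if $0\le\rho\sgn y\le1$ (that is, $|\omega|\le1$), $\rho$ vanishes outside some strip $|y|\le Y$, and $\int\jb{x}^{1/2}|y\rho|\,dz<\infty$. It is localized if moreover $\int\jb{x}^{2}|y\rho|\,dz<\infty$.

A solution is a weak-$*$ continuous curve $\rho(t)$, $t\ge0$, of admissible functions which solves \eqref{euler}--\eqref{BS} in the sense of distributions, with $Y$ and $\int\jb{x}^{1/2}|y\rho|\,dz$ bounded on bounded time intervals.
\end{df}

Here $\jb{x}=(1+x^2)^{1/2}$. Every bounded $\eta_0$ with $x\eta_0\in L^2$ gives a localized datum. So does every rearrangement or mixture of the two fluids inside a bounded set. We define
\[
M(t,R)=\int_{x<R}|y\rho(t)|\,dz,\qquad P=\int|y\rho_0|\,dz,\qquad A=\int\rho_0\,dz .
\]
Thus $P$ is the momentum, $M(t,R)$ is the momentum to the left of $x=R$, and $A$ is the net area. For a graph, $M(t,R)=\frac12\int_{-\infty}^R\eta^2dx$. When $A=0$ the energy
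\[
E=\int y^2|\rho_0|\,dz+\frac12\int|v_0|^2\,dz
\]
is finite. We obtain two results.
\begin{enumerate}
\item \underline{Stability for data of any size:} the flow returns to $u_*$ on half-planes whose boundary may advance almost like $t^{1/2}$.
\item \underline{The rate:} on a fixed half-plane the momentum decays with exponent $1/4$, and no better when $A\ne0$.
\end{enumerate}
Throughout, $c$ and $C$ are absolute constants, while $C_0$ may depend on $\rho_0$.

\begin{thm}\label{main}
Let $\rho_0$ be localized. There is a solution with initial datum $\rho_0$. Every such solution satisfies $\|u(t)-u_*\|_{L^\infty}\le CP^{1/3}$ for all $t$, and:
\begin{enumerate}
\item for $t\ge2$ and $R\ge0$,
\[
M(t,R)\le C_0\Big(\frac{\log^3t}{t}\Big)^{1/4}+C_0R\Big(\frac{\log t}{t}\Big)^{1/2};
\]
\item if $A=0$, then for $t>0$ and $R\ge(Et)^{1/4}$,
\[
M(t,R)\le CR\Big(\frac Et\Big)^{1/2}+CM(0,-R),
\]
and in particular $M(t,R)=O(t^{-1/4})$ for each fixed $R$.
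\end{enumerate}
Moreover, as $t\to\infty$, $\omega(t)\to\omega_*$ in $L^p_{\rm loc}$ for $1\le p<\infty$, and
\[
\sup_{x<R(t),\ y\in\R}|u(t)-u_*|\to0\qquad\text{whenever } R(t)=o\big((t/\log t)^{1/2}\big).
\]
\end{thm}

\begin{thm}\label{sharp}
Let $\rho_0$ be localized with $A\neq0$, and let $R_0\in\R$. Every solution satisfies
\[
M(t,R_0)\ge \frac{cA^2}{t^{1/4}\log^2t}
\]
for all sufficiently large $t$ with $|\sin t|\ge1/2$.
\end{thm}

\begin{rem}
The front may overturn and filament; the theorems hold regardless. Since the total momentum is conserved, it cannot decay on the whole plane, and theorem \ref{main} says that all of it leaves through $x=+\infty$. We do not know whether $u-u_*$ tends to zero uniformly on $\R^2$. The proof uses that the two values of $\omega_*$ are opposite. It does not use, or prove, uniqueness of solutions.
\end{rem}

\subsection{Sketch of the proof of theorem \ref{main}.}
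The computations in this subsection are formal. Let $\chi=(1+\omega)/2\in[0,1]$ be the fraction of lower fluid, and consider the positive measure
\begin{equation}\label{mu}
d\mu=\chi(z)\big(1-\chi(\tilde z)\big)\one_{y>\tilde y}\,dz\,d\tilde z,
\end{equation}
which counts pairs of particles in the wrong vertical order. For $A=0$ one finds
\begin{equation}\label{virial}
\frac d{dt}\int x|y\rho|\,dz=\frac2\pi\int\frac{(y-\tilde y)^2}{|z-\tilde z|^2}\,d\mu\ \ge0 .
\end{equation}
The right-hand side is the excess of a nonlocal perimeter over that of a half-plane. Its sign is the minimality of half-spaces, proved with a calibration by Cabr\'e \cite{Ca} and Pagliari \cite{Pa}. This is why we need no smallness.

For a shallow graph the right-hand side of \eqref{virial} is approximately
\[
\frac1{12\pi}\iint\frac{(\eta(x)-\eta(\tilde x))^4}{(x-\tilde x)^2}\,dx\,d\tilde x .
\]
A bump of width $R$ and energy $E$ therefore has momentum about $E/R$ and drifts with speed about $E/R^3$. At time $t$ only widths $R\gtrsim(Et)^{1/4}$ have stayed in place. This explains the rate.

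We localize \eqref{virial} by replacing $x$ with a bounded weight, as is done near Couette flow in \cite{GL2}. Three difficulties appear. First, the good term is quartic, whereas the weight creates a quadratic error. We remove it with a correction of the functional, in the manner of normal forms \cite{Sh} and modified energies \cite{HITW}. The corrected density is still nonnegative. Second, the remaining errors are quartic, like the good term. We control them through a pointwise lower bound, similar in spirit to the nonlinear maximum principle of Constantin and Vicol \cite{CV}. At scale $R$ this leaves an error $E^2/R^5$. Third, we must show that little momentum leaks to the left. For this we use a moving weight, as in the monotonicity arguments of Martel and Merle \cite{MM}.

\subsection{The outline of the paper.}
Section \ref{S2} constructs solutions. In section \ref{S3} we express the dynamics and the energy in terms of $\mu$. Section \ref{S4} contains the monotonicity formula. Theorems \ref{main} and \ref{sharp} are proved in section \ref{S5}.

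\section{Solutions near the front}\label{S2}

For two points $z,\tilde z$ we put
\[
h=x-\tilde x,\qquad s=y-\tilde y,\qquad q=h^2+s^2 .
\]
A tilde on a function means that it is evaluated at $\tilde z$. Thus $v=\frac1\pi\int q^{-1}(-s,h)\tilde\rho\,d\tilde z$. We write $\Lambda=H\partial_x$, and recall that $e^{-r\Lambda}$ and $He^{-r\Lambda}$ have kernels $\frac{r}{\pi(h^2+r^2)}$ and $\frac{h}{\pi(h^2+r^2)}$. Define
\[
\zeta(x)=\int\rho\,dy,\qquad n_j(x)=\int|y|^{j-1}|\rho|\,dy,\quad j=1,2,3 .
\]
For a graph, $\zeta=\eta$ and $n_j=|\eta|^j/j$. In general, $0\le\rho\sgn y\le1$ gives
\begin{equation}\label{moments}
\zeta^2\le2n_2,\qquad n_1\lesssim n_2^{1/2}\lesssim n_3^{1/3}.
\end{equation}

\begin{lem}\label{BSlem}
Let $\rho$ be admissible with momentum $P$, and let $G(x)=\sup_y\int q^{-1/2}|\tilde\rho|\,d\tilde z$. Then
\[
G\lesssim P^{1/3},\qquad \int_{q>L^2}q^{-1/2}|\tilde\rho|\,d\tilde z\lesssim(P/L)^{1/2}.
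\]
Moreover $n_1\in L^{3/2}$ and $G\in L^3$, so that $\iint q^{-1/2}|\rho\tilde\rho|<\infty$, with bounds that depend only on $\int\jb{x}^{1/2}n_2$.
\end{lem}

\begin{proof}
By \eqref{moments}, the integral of $|\rho|$ over a disc of radius $r$ is at most $C\min(r^2,(rP)^{1/2})$. Summing over dyadic radii gives the first two bounds. Since $\jb{x}^{1/4}n_1\in L^2$, H\"older's inequality gives $n_1\in L^{3/2}$. Finally $q^{-1/2}\le|h|^{-4/5}|s|^{-1/5}$, so $G\lesssim|\cdot|^{-4/5}*n_1^{4/5}$. This is in $L^3$ by the Hardy--Littlewood--Sobolev inequality.
\end{proof}

In particular $v$ is bounded and continuous, and \eqref{euler} means that
\begin{equation}\label{weak}
\frac d{dt}\int\Psi\rho\,dz=\int\rho\,u\cdot\nabla\Psi\,dz+\int(\Psi v_2)(x,0)\,dx
\end{equation}
for $\Psi\in C^1_c$. Lemma \ref{BSlem} allows us to take $\Psi=y\phi(x)$ with $\phi$ and $\phi'$ bounded. After symmetrization,
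\begin{equation}\label{localmom}
\frac d{dt}\int\phi\,n_2\,dx=\int\phi'\,yu_1\rho\,dz+\frac1{2\pi}\iint\Phi\,\frac{h^2}q\,\rho\tilde\rho,\qquad
\Phi=\frac{\phi-\tilde\phi}{h}.
\end{equation}

\begin{prop}\label{exist}
Every admissible $\rho_0$, supported in $|y|\le Y_0$, is the initial datum of a solution. For every solution, $\int n_2\,dx=P$ is constant, $|v|\le V:=CP^{1/3}$, and $\rho(t)$ is supported in $|y|\le Y_0+Vt$.
\end{prop}

\begin{proof}
Conservation of $P$ is \eqref{localmom} with $\phi=1$, and lemma \ref{BSlem} then bounds $v$. The test function $\sgn y\,(|y|-Y_0-Vt)_+^2$ gives the bound on the support.

For existence, restrict $\rho_0$ to $|x|<1/\ep$ and multiply the kernel in \eqref{BS} by a smooth radial cutoff with values in $[0,1]$, compactly supported in $\R^2\setminus\{0\}$ and equal to $1$ for $\ep\le|z|\le1/\ep$. The velocity is then Lipschitz and divergence free, so Picard iteration on the flow map gives a global solution with $0\le\chi\le1$. Gronwall's inequality for $\int e^{-|x-x_0|}|\rho|\,dz$, $x_0\in\R$, shows that it is exponentially localized in $x$. The bounds above hold uniformly in $\ep$.

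Now take $\phi=\jb{x}^{1/2}$ in the analogue of \eqref{localmom}. The first term is bounded on bounded time intervals. The second is at most
\[
\iint\frac{n_1\tilde n_1}{(\jb{x}+\jb{\tilde x})^{1/2}}\,dx\,d\tilde x\lesssim\int\jb{x}^{1/2}n_1^2\,dx\lesssim\int\phi\,n_2\,dx,
\]
by Schur's test with the function $\jb{x}^{-1/2}$. Hence $\int\jb{x}^{1/2}n_2$ is locally bounded in time, uniformly in $\ep$. By Arzel\`a--Ascoli, a subsequence converges weak-$*$ for every $t$. By the tail bound in lemma \ref{BSlem} the velocities converge pointwise and boundedly, and we can pass to the limit in \eqref{weak}.
\end{proof}

The class of solutions is invariant under translations in $x$ and under the scaling
\begin{equation}\label{scaling}
\rho^R(z,t)=\rho(Rz,t),
\end{equation}
which divides the momentum by $R^3$.

\section{Pairs of particles in the wrong order}\label{S3}

\subsection{Two properties of $\mu$}
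Recall \eqref{mu}, where $\chi=\one_{y<0}+\rho$.

\begin{lem}\label{mulem}
Let $k(z,\tilde z)=k(\tilde z,z)$. If $k\ge0$, then
\begin{equation}\label{dom}
\int k\,d\mu\le\int|\rho(z)|\int_{|\tilde y|<|y|}k\,d\tilde z\,dz .
\end{equation}
For $k$ of any sign,
\begin{equation}\label{calib}
\int k\,d\mu=\int\rho(z)\int_0^y\!\!\int_\R k\,d\tilde x\,d\tilde y\,dz-\frac12\iint k\,\rho\tilde\rho,
\end{equation}
provided that the integrals on the right converge absolutely.
\end{lem}

\begin{proof}
Let $y>\tilde y$. If $|y|>|\tilde y|$, then $y>0$ and $\chi=|\rho|$. If $|\tilde y|>|y|$, then $\tilde y<0$ and $1-\tilde\chi=|\tilde\rho|$. Exchanging $z$ and $\tilde z$ in the second case gives \eqref{dom}. Also
\[
\chi(1-\tilde\chi)\one_{y>\tilde y}=\rho\,\one_{0<\tilde y<y}-\tilde\rho\,\one_{\tilde y<y<0}-\rho\tilde\rho\,\one_{y>\tilde y}
\]
almost everywhere, and the same exchange gives \eqref{calib}.
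\end{proof}

Since $\int_\R|s|q^{-1}d\tilde x=\pi$, lemma \ref{BSlem} shows that \eqref{calib} applies whenever $k=O(|s|/q)$ on the strip $|y|,|\tilde y|\le Y$.

\subsection{The equation for $\zeta$}
For a bounded function $w(x)$ let
\[
\cN[w]=\frac1\pi\int\frac{(w-\tilde w)\,s}{q}\,d\mu .
\]
From \eqref{dom} and \eqref{calib} we get
\begin{gather}
|\cN[w]|\le4P\|w\|_{L^\infty},\label{Ncrude}\\
\cN[w]=\int wu_1\rho\,dz-\int\rho\int_0^{|y|}e^{-r\Lambda}w\,dr\,dz .\label{Nformula}
\end{gather}

\begin{prop}\label{zetaeq}
For every solution, $\zeta$ is bounded in $L^2$ and Lipschitz in time with values in $H^{-2}$. For almost every $t$ and all $W\in H^2$,
\begin{equation}\label{zeta}
\frac d{dt}\int W\zeta\,dx=\int WH\zeta\,dx+\cN[W'].
\end{equation}
\end{prop}

\begin{proof}
Let $W\in C_c^\infty$. Since $\Lambda H=-\partial_x$,
\[
\int Wv_2(x,0)\,dx=-\int\rho\,e^{-|y|\Lambda}HW\,dz=\int WH\zeta\,dx-\int\rho\int_0^{|y|}e^{-r\Lambda}W'\,dr\,dz .
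\]
Together with \eqref{weak} and \eqref{Nformula}, this is \eqref{zeta}. The rest follows from \eqref{moments}, \eqref{Ncrude} and density.
\end{proof}

\subsection{The energy}
The quantity that we will need at scale $R$ is
\[
\cE_R[\rho]=\int n_3\,dx+\int\frac{|\hat\zeta(\xi)|^2}{|\xi|+1/R}\,d\xi .
\]
It increases with $R$, and $\cE_1[\rho^R]=R^{-4}\cE_R[\rho]$. The energy is infinite when $A\neq0$, so we truncate it at a large scale $L$:
\[
E_L=\int n_3\,dx+\iint k_L\,\rho\tilde\rho,\qquad k_L=\frac1{2\pi}\log\frac{h^2+L^2}{q}.
\]

\begin{prop}\label{energy}
Suppose that a solution is supported in $|y|\le L/3$ on $[0,T]$. Then for $t\le T$ and $R\le L$,
\[
\cE_R[\rho(t)]\lesssim E_L(t),\qquad |E_L(t)-E_L(0)|\lesssim tP^{3/2}L^{-1/2}.
\]
\end{prop}

\begin{proof}
On the strip, $0\le k_L\le\log(1+L^2/h^2)$, which is integrable in $h$, and $|\nabla k_L|\lesssim q^{-1/2}$. The Fourier transform of $k_L$ in $h$ is $(e^{-|s\xi|}-e^{-L|\xi|})/|\xi|$.

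Apply \eqref{calib} to $k=\frac1\pi\log(1+s^2/h^2)\ge0$, for which $\int k\,d\tilde x=2|s|$. This gives
\[
E_L=\int k\,d\mu+\int\zeta\,\Lambda^{-1}(1-e^{-L\Lambda})\zeta\,dx .
\]
Since $1-e^{-a}\ge a/(1+a)$, the second term of $\cE_R$ is bounded by $CE_L$.

For the first term it suffices to show that $\iint k_L\rho\tilde\rho\ge0$, and we may assume that $\rho$ has compact support. Let $a=|\xi|>0$, $f=\hat\rho(\xi,\cdot)$ and $U=\frac1{2a}e^{-a|\cdot|}*f$, so that $-U''+a^2U=f$. Testing this equation with $e^{-a(|y|-L)_+}$ and using Cauchy--Schwarz, we get
\[
\Big|\int f\,dy\Big|^2\le2a(1+aL)\int\big(|U'|^2+a^2|U|^2\big)dy=(1+aL)\iint e^{-a|s|}f(y)\overline{f(\tilde y)}\,dy\,d\tilde y .
\]
As $1+aL\le e^{aL}$, each frequency contributes a nonnegative amount.

We now differentiate $E_L$. Let $\Psi=2\int k_L\tilde\rho\,d\tilde z$ and $w_L=He^{-L\Lambda}\zeta$. Then
\[
\nabla(\Psi+y|y|)=2(w_L-u_2,\ u_1).
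\]
In particular $v_2=w_L-\frac12\partial_x\Psi$, and \eqref{weak} gives
\[
\frac{dE_L}{dt}=\int\rho\,u\cdot\nabla(\Psi+y|y|)\,dz+\int(\Psi v_2)(x,0)\,dx=2\int w_Lu_1\rho\,dz+\int\Psi(x,0)\,w_L\,dx .
\]
To justify the first equality, replace $q$ by $q+\ep^2$, cut off $x$ and $\tilde x$ at $1/\ep$, and apply \eqref{weak} in each variable. Dominated convergence applies because $\iint q^{-1/2}|\rho\tilde\rho|<\infty$, $\int k_L|\tilde\rho|\,d\tilde z\in L^{3/2}_x$ and $v_2(\cdot,0)\in L^3$. The same integrability gives $\int(\Psi\partial_x\Psi)(x,0)\,dx=0$. Next,
\[
\Psi(\cdot,0)=2\Lambda^{-1}(1-e^{-L\Lambda})\zeta-2\int\!\!\int_0^{|y|}e^{-r\Lambda}\rho(\cdot,y)\,dr\,dy,
\]
and the first term is orthogonal to $w_L$ because $H$ is antisymmetric. Hence $dE_L/dt=2\cN[w_L]$ by \eqref{Nformula}. We conclude with \eqref{Ncrude} and $\|w_L\|_{L^\infty}\lesssim(P/L)^{1/2}$.
\end{proof}

\begin{cor}\label{encor}
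Let $\rho_0$ be localized. For large $T$ we have $\cE_R[\rho(t)]\le C_0\log T$ for all $t\le T$ and $R\le T^2$. If $A=0$, then $\cE_R[\rho(t)]\le CE$ for all $t$ and $R$.
\end{cor}

\begin{proof}
Initially $n_1$ is bounded and $\jb{x}^{1/4}n_1\in L^1$. Hence $E_L(0)\le C_0\log L$ for large $L$, and we take $L=T^2$. If $A=0$, then at time zero
\[
\iint\log(h^2+L^2)\,\zeta\tilde\zeta=\iint\log(1+h^2/L^2)\,\zeta\tilde\zeta\to0\qquad\text{as }L\to\infty,
\]
while $-\frac1{2\pi}\iint\log q\;\rho\tilde\rho=\frac12\int|v|^2$. So $E_L(0)\to E$, and we let $L\to\infty$ in proposition \ref{energy}.
\end{proof}

\section{A monotonicity formula}\label{S4}

In this section $\cE=\cE_1[\rho]$. Fix a smooth $\psi>0$ with $\psi=x^{-2}$ for $x\le-1$ and $\psi=x^{-4}$ for $x\ge1$, and let $\sigma(x)=\int_x^\infty\psi$. Then
\begin{equation}\label{weight}
|\psi^{(j)}|\lesssim_j\jb{x}^{-j}\psi,\qquad \tilde\psi^{-1}\lesssim\jb{h}^4\psi^{-1},\qquad \sigma\approx\jb{x_+}^{-3}.
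\end{equation}
The slow decay of $\psi$ on the left is used in lemma \ref{flux}, and its fast decay on the right in proposition \ref{unit}. We measure the local size of the solution by
\[
Q=\int\psi^{1/2}n_3\,dx .
\]
For $f\ge0$, \eqref{moments} and H\"older's inequality give
\begin{equation}\label{holder}
\int fn_1\lesssim Q^{1/3}\Big(\int f^{3/2}\psi^{-1/4}\Big)^{2/3},\qquad
\int fn_2\lesssim Q^{2/3}\Big(\int f^{3}\psi^{-1}\Big)^{1/3}.
\end{equation}

\subsection{Normal form correction}
We replace the momentum density $n_2$ with
\[
\nu=n_2+\tfrac14\big((H\zeta)^2-\zeta^2\big).
\]
It satisfies $\int\nu\,dx=P$ and, by \eqref{moments}, $\nu\ge n_2/2$. For a bounded weight $\phi$,
\[
\int\phi\,\nu\,dx=\int\phi\,n_2\,dx+\frac12\int\zeta B\zeta\,dx,\qquad B=-\tfrac12(\phi+H\phi H)=\tfrac12[\phi,H]H .
\]

\begin{lem}\label{comm}
Suppose that $|\phi^{(j)}|\lesssim\jb{x}^{-j}$ for $0\le j\le4$. Then $B$ is symmetric and bounded from $L^2$ to $H^2$, and
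\[
|(B\zeta)^{(j)}(x)|\lesssim\cE^{1/2}\jb{x}^{-j-1/2}\quad(j=1,2),\qquad \Big|\int\phi\,(\nu-n_2)\,dx\Big|\lesssim\cE .
\]
\end{lem}

\begin{proof}
We have $B\zeta(x)=\frac1{2\pi}\int\Phi\,H\zeta(\tilde x)\,d\tilde x$. For $i\le1$ and $j\le2$,
\[
|\partial_x^j\partial_{\tilde x}^i\Phi|\lesssim\jb{x}^{-j}(\jb{x}+|h|)^{-1}.
\]
This follows from $\Phi=\int_0^1\phi'(\tilde x+ah)\,da$ if $|h|\le\jb{x}/2$, and from the definition of $\Phi$ otherwise. Hence $\|\partial_x^j\Phi(x,\cdot)\|_{H^1}\lesssim\jb{x}^{-j-1/2}$, and $|(B\zeta)^{(j)}|\lesssim\jb{x}^{-j-1/2}\|\zeta\|_{H^{-1}}$. As $B$ is bounded on $L^2$, it maps $L^2$ to $H^2$. By symmetry and interpolation it maps $H^{-1}$ to $H^1$. Finally, $\|\zeta\|^2_{H^{-1}}\lesssim\cE$.
\end{proof}

From now on $\phi=-\sigma$, so that $\phi'=\psi$ and $\Phi>0$. In \eqref{localmom} we write $u_1=|y|+v_1$ and $h^2/q=1-s^2/q$, and we symmetrize the term with $v_1$. Since $\frac1{2\pi}\iint\Phi\zeta\tilde\zeta=\int\phi\zeta H\zeta$, we obtain
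\[
\frac d{dt}\int\phi\,n_2\,dx=\int\phi\,\zeta H\zeta\,dx+\cF,
\]
where
\begin{equation}\label{F}
\cF=\int\psi n_3\,dx-\frac12\iint k\,\rho\tilde\rho,\qquad k=\frac{s\,(y\psi-\tilde y\tilde\psi+s\Phi)}{\pi q}.
\end{equation}
By proposition \ref{zetaeq} and lemma \ref{comm}, $\frac12\int\zeta B\zeta$ is Lipschitz in time, with derivative $\int B\zeta\,H\zeta+\cN[(B\zeta)']$. Since $H^2=-1$, we have $\int B\zeta\,H\zeta=-\int\phi\zeta H\zeta$. The quadratic terms cancel:
\begin{equation}\label{identity}
-\frac d{dt}\int\sigma\nu\,dx=\cF+\cN[(B\zeta)'] .
\end{equation}

\subsection{The flux}
Let $g(y)=\min(|y|^3,y^2)$ and, for $0<\ell<1$,
\[
D=\int_{|h|<\ell}(\psi+\tilde\psi)\frac{s^2}q\,d\mu+\int\psi\,g\,|\rho|\,dz .
\]

\begin{lem}\label{flux}
There is an absolute constant $\ell$ for which $\cF\ge cD-CQ^{4/3}$.
\end{lem}

\begin{proof}
Applying \eqref{calib} to $k\one_{|h|<\ell}$, we find
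\begin{equation}\label{split}
\cF=\int\Theta|\rho|\,dz+\int_{|h|<\ell}k\,d\mu-\frac12\iint_{|h|\ge\ell}k\,\rho\tilde\rho,\qquad
\Theta=\psi y^2-\int_{I_y}\int_{|h|<\ell}k\,d\tilde x\,d\tilde y,
\end{equation}
where $I_y$ is the interval between $0$ and $y$. Note that
\begin{equation}\label{kk}
\pi qk=s^2(\psi+\Phi)+s\tilde y(\psi-\tilde\psi).
\end{equation}
In parts 1 and 2 the constants do not depend on $\ell$.

{\bf Part 1: the term with $\Theta$.} For $\tilde y\in I_y$ and $|h|<1$, Taylor's formula gives
\[
\pi qk=2\psi s^2+h\psi's(\tilde y-s/2)+O\big(\psi|y||s|h^2\big).
\]
The second term is odd in $h$ and does not contribute. Since $|s|h^2/q\le\min(|s|,1)$, the third contributes $O(\ell\psi g)$. The first would contribute exactly $\psi y^2$ if $h$ ranged over $\R$. Hence
\[
\Theta=\frac{4\psi}\pi\int_0^{|y|}s\arctan\frac s\ell\,ds+O(\ell\psi g)\ge(c-C\ell)\,\psi g .
\]

{\bf Part 2: nearby pairs.} Fix $c_1>0$ such that $\pi c_1(\psi+\tilde\psi)\le\psi/2$ for $|h|<1$. Let $k^-$ be the negative part of the symmetric kernel $k-c_1(\psi+\tilde\psi)s^2/q$. For $|\tilde y|<|y|$ and $|h|<1$, \eqref{kk} gives $\pi qk\ge\psi(s^2-C|shy|)$. So $k^-$ vanishes unless $|s|\le2C|hy|$, and there
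\[
k^-\lesssim\psi|y|\frac{|sh|}q\lesssim\psi|y|\min(|y|,1).
\]
The set of $(h,s)$ with $|h|<\ell$ and $|s|\le2C|hy|$ has measure $O(\ell^2|y|)$. By \eqref{dom},
\[
\int_{|h|<\ell}k^-\,d\mu\lesssim\ell^2\int\psi g|\rho|\,dz .
\]
We fix $\ell$ so small that the first two terms in \eqref{split} add up to at least $cD$.

{\bf Part 3: distant pairs.} By \eqref{F} and symmetry, the last term in \eqref{split} is bounded by a constant times
\[
\iint\frac{\psi\,n_2\tilde n_2}{\jb{h}^2}\,dx\,d\tilde x+\iint\frac{(\psi+\Phi)\,n_3\tilde n_1}{\jb{h}^2}\,dx\,d\tilde x .
\]
By \eqref{weight} and \eqref{holder}, $\int\jb{h}^{-2}\tilde n_2\,d\tilde x\lesssim Q^{2/3}\psi^{-1/3}$ and $\int\psi^{2/3}n_2\,dx\lesssim Q^{2/3}$. So the first integral is $O(Q^{4/3})$. By \eqref{holder}, the same bound for the second integral follows from
\begin{equation}\label{claim}
\int(\psi+\Phi)^{3/2}\jb{h}^{-3}\,\tilde\psi^{-1/4}\,d\tilde x\lesssim\psi^{3/4}.
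\end{equation}
By \eqref{weight}, the term $\psi$ contributes $O(\psi^{5/4})$ to the left side. So does $\Phi$ on $|h|\le\jb{x}/2$, where $\Phi\lesssim\psi$. In the remaining region $|h|\approx\jb{x}+\jb{\tilde x}$ and $\Phi\lesssim1/|h|$, and there are three cases.
\begin{itemize}
\item If $\tilde x<0$, then $\tilde\psi^{-1/4}\lesssim|h|^{1/2}$, and $\Phi$ contributes $O(\jb{x}^{-3})$.
\item If $x<0<\tilde x$, then $\tilde\psi^{-1/4}\lesssim|h|$, and $\Phi$ contributes $O(\jb{x}^{-5/2})$. Here $\psi^{3/4}\approx\jb{x}^{-3/2}$.
\item If $x,\tilde x>0$, then $\Phi\lesssim(\jb{x}^{-3}+\jb{\tilde x}^{-3})/|h|$, and it contributes $O(\jb{x}^{-9/2})$.
\end{itemize}
Since $\psi^{3/4}\gtrsim\jb{x}^{-3}$, this proves \eqref{claim}.
\end{proof}

The next lemma handles the last term in \eqref{identity}. Its dependence on $\delta$ is needed for theorem \ref{sharp}.

\begin{lem}\label{Nlem}
Suppose that $|w|\le\lambda\jb{x}^{-3/2}$ and $|w'|\le\lambda\jb{x}^{-5/2}$. For $0<\delta\le1$,
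\[
|\cN[w]|\le\delta D+C\lambda Q\log(2/\delta)+C\lambda^4 .
\]
\end{lem}

\begin{proof}
Let $k_w=|w-\tilde w||s|/q$. Splitting the integral at $|h|=\jb{x}/2$, we find
\[
\int_{|h|\ge\ell}\frac{|w-\tilde w|}{h^2}\,d\tilde x\lesssim\lambda\jb{x}^{-5/2}\log(2\jb{x})+\|w\|_{L^1}\jb{x}^{-2}\lesssim\lambda\psi^{1/2}.
\]
By \eqref{dom}, the region $|h|\ge\ell$ contributes $O(\lambda Q)$.

The part of $|h|<\ell$ where $k_w\le\delta(\psi+\tilde\psi)s^2/q$ contributes at most $\delta D$. The rest of $|h|<\ell$ is a symmetric set. On it, $k_w\lesssim\lambda\jb{x}^{-5/2}|hs|/q$, and therefore $|h|\ge|s|/a$ with $a=C\lambda\jb{x}^{3/2}/\delta$. By \eqref{dom}, its contribution is at most a constant times
\begin{multline*}
\lambda\int\jb{x}^{-5/2}|\rho|\int_0^{2|y|}s\log_+\frac as\,ds\,dz\\
\lesssim\lambda\int\jb{x}^{-5/2}y^2|\rho|\Big(\log\frac{2\jb{x}}\delta+\log_+\frac\lambda{|y|}\Big)dz
\lesssim\lambda Q\log\frac2\delta+\lambda^4 .
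\end{multline*}
For the last term we used $|\rho|\le1$.
\end{proof}

\subsection{Coercivity}

\begin{lem}\label{coer}
$Q^2\lesssim\cE D$.
\end{lem}

\begin{proof}
Take $\theta\in C_c^\infty(-1,1)$ with $0\le\theta\le1$ and $\int\theta=1$. Let $\zeta_r=r^{-1}\theta(\cdot/r)*\zeta$ and
\[
\kappa(x)=\sup_{0<r\le1}r^{1/2}|\zeta_r(x)| .
\]
Then $\kappa^2\le\int_0^1(2|\zeta_r|^2+|r\partial_r\zeta_r|^2)\,dr$, so $\int\kappa^2dx\lesssim\cE$ by Plancherel's theorem.

For $y>0$ let
\[
J(z)=g(y)+\int_{|h|<\ell,\ \tilde y<y}\frac{s^2}q(1-\tilde\chi)\,d\tilde z .
\]
For $y<0$ define $J$ in the same way, with $\tilde y>y$ and with $\tilde\chi$ in place of $1-\tilde\chi$. Then $D\ge\int\psi J|\rho|\,dz$. We claim that
\begin{equation}\label{Jlow}
J(z)\gtrsim\frac{|y|^3}r\gtrsim\frac{|y|^5}{|y|^3+\kappa^2},\qquad r:=\max\Big(|y|,\frac{16\kappa^2}{y^2}\Big).
\end{equation}
By symmetry we may take $y>0$. If $r>\ell$, then $y^3/r\lesssim g(y)$. If $r\le\ell$, then $|\zeta_r(x)|\le\kappa r^{-1/2}\le y/4$. Since $\rho\ge0$ in the upper half-plane,
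\[
\int_{\tilde y<y/2}(1-\tilde\chi)\,d\tilde y=\frac y2-\int_{\tilde y<y/2}\tilde\rho\,d\tilde y\ge\frac y2-\tilde\zeta .
\]
Moreover $s^2/q\ge y^2/(5r^2)$ for $|h|<r$ and $\tilde y<y/2$. Hence
\[
J\ge\frac{y^2}{5r^2}\int\theta\Big(\frac hr\Big)\Big(\frac y2-\tilde\zeta\Big)d\tilde x\ge\frac{y^3}{20r},
\]
which proves \eqref{Jlow}.

For fixed $x$, the heights with $|y|^3<3n_3/4$ account for at most half of the integral $n_3$. Using \eqref{Jlow} at the other heights,
\[
\int J|\rho|\,dy\gtrsim\frac{n_3^2}{n_3+\kappa^2}.
\]
By Cauchy--Schwarz, $Q^2\lesssim D\int(n_3+\kappa^2)\,dx\lesssim\cE D$.
\end{proof}

\begin{prop}\label{mono}
For every solution, $m(t)=\int\sigma\nu\,dx$ is locally Lipschitz, and almost everywhere
\begin{equation}\label{monoeq}
\frac{dm}{dt}\le-cD+C\cE^2 .
\end{equation}
For $b\in\R$ and $0<r\le1$,
\begin{equation}\label{monoscaled}
\frac d{dt}\int\sigma\Big(\frac{x-b}r\Big)\nu\,dx\le C\cE^2r^{-5}.
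\end{equation}
\end{prop}

\begin{proof}
By lemma \ref{comm}, we may apply lemma \ref{Nlem} to $w=(B\zeta)'$ with $\lambda=C\cE^{1/2}$ and a small absolute $\delta$. With \eqref{identity} and lemma \ref{flux} this gives
\[
\frac{dm}{dt}\le-cD+C\big(Q^{4/3}+\cE^{1/2}Q+\cE^2\big).
\]
By lemma \ref{coer}, $Q^{4/3}\lesssim\cE^{2/3}D^{2/3}$ and $\cE^{1/2}Q\lesssim\cE D^{1/2}$. Young's inequality gives \eqref{monoeq}. After a translation and the scaling \eqref{scaling}, \eqref{monoeq} bounds the left side of \eqref{monoscaled} by $Cr^3(r^{-4}\cE_r)^2$, and $\cE_r\le\cE_1$.
\end{proof}

\section{Decay estimates}\label{S5}

\subsection{Decay at unit scale}
From now on $\cE$ is a positive constant that bounds $\cE_1[\rho(t)]$. The estimates of section \ref{S4} remain true with this constant.

\begin{prop}\label{unit}
Suppose that $\cE_1[\rho(t)]\le\cE$ on $[0,T]$, with $\cE T\le1$, and let $p=M(0,-1)$. Then
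\[
M(t,1)\lesssim m(t)\lesssim(\cE/t)^{1/2}+p,\qquad 0<t\le T .
\]
\end{prop}

\begin{proof}
The first inequality follows from $n_2\le2\nu$. Write $\tau=\cE t$. Let $T_0=\min(T,\tau_0/\cE)$, where $\tau_0<1$ is a small absolute constant, and put
\[
S=\sup_{t\le T_0}\tau^{1/2}m(t)<\infty,\qquad K=p+\cE+S .
\]

{\bf Part 1: the momentum on the left.} For $0<t\le T_0$ let
\[
m_-(t)=\int\sigma(X)\,\nu\,dx,\qquad X=\frac{x+2+\tau^{0.01}}{\tau^{0.19}} .
\]
We compute
\[
\partial_t\sigma(X)=t^{-1}\psi(X)\big(0.19X-0.01\tau^{-0.18}\big).
\]
This is positive only where $X>\tau^{-0.18}/19$. There $X\gtrsim\tau^{-0.18}\jb{x_+}$ and $X\psi(X)\lesssim X^{-3}$. So $\partial_t\sigma(X)\le Ct^{-1}\tau^{0.54}\sigma(x)$ everywhere. Since $\nu\ge0$, \eqref{monoscaled} gives
\[
\frac{dm_-}{dt}\le C\cE^2\tau^{-0.95}+Ct^{-1}\tau^{0.54}m\le\frac Ct\big(\cE\tau^{0.05}+S\tau^{0.04}\big).
\]
For each $r>0$ we have $\sigma(X)\le C\sigma((x+2)/r)$ when $t$ is small. Letting $t\to0$ and then $r\to0$,
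\[
\limsup_{t\to0}m_-(t)\lesssim\int_{x<-2}\nu(0)\,dx\lesssim p+\cE .
\]
The last inequality is lemma \ref{comm} for a cutoff equal to $1$ for $x<-2$ and to $0$ for $x>-1$. Integrating in time,
\begin{equation}\label{left}
M(t,-3)\lesssim m_-(t)\lesssim K,\qquad t\le T_0 .
\end{equation}

{\bf Part 2: a differential inequality.} By \eqref{holder}, $\int_{x>-3}\sigma n_2\,dx\lesssim Q^{2/3}$. Together with lemma \ref{comm} and \eqref{left}, this shows that $m\lesssim K+Q^{2/3}$. By lemma \ref{coer}, \eqref{monoeq} and $\cE\le K$, there is an absolute constant $C_1$ such that
\[
\frac{dm}{dt}\le-\frac{c\,m^3}\cE\qquad\text{wherever } m>C_1K .
\]
If $m(t)>C_1K$, then $m>C_1K$ on all of $[0,t]$, and we can integrate. Thus
\[
m(t)\le C_1K+C(\cE/t)^{1/2},\qquad t\le T_0 .
\]
Multiplying by $\tau^{1/2}$ gives $S\le C_1\tau_0^{1/2}(p+\cE+S)+C\cE$. The constants do not depend on $\tau_0$, so we can fix $\tau_0$ with $C_1\tau_0^{1/2}\le1/2$. Then $K\lesssim p+\cE$. Since $\cE\le(\cE/t)^{1/2}$, the proposition follows for $t\le T_0$. For $T_0<t\le T$, \eqref{monoeq} gives $m(t)\le m(T_0)+C\cE\lesssim p+\cE$.
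\end{proof}

\subsection{Proof of theorem \ref{main}}
Existence and the uniform bound are in proposition \ref{exist}. Suppose that $\cE_R[\rho]\le e$ on $[0,t]$ and that $R^4\ge et$. Proposition \ref{unit}, applied to $\rho^R$ with $\cE=eR^{-4}$, gives
\begin{equation}\label{final}
M(t,R)\lesssim R(e/t)^{1/2}+M(0,-R).
\end{equation}
Note that $M(t,\cdot)$ is increasing and that $M(0,-R)\le C_0R^{-2}$.

If $A=0$, corollary \ref{encor} allows $e=CE$ with $C\ge1$. Using \eqref{final} with $C^{1/4}R$ in place of $R$ proves part 2.

In general, for large $t$ and $R\le t^2$ we may take $e=C_0\log t$. Using \eqref{final} with $\max(R,(et)^{1/4})$ in place of $R$ proves part 1 in this range. For bounded $t$, or for $R>t^2$, part 1 follows from $M\le P$.

By \eqref{moments}, $\int_{|x|<R}|\rho|\,dz\lesssim(RM(t,R))^{1/2}\to0$. Since $|\rho|\le1$, this gives convergence in $L^p_{\rm loc}$. Finally, split $\rho$ along the line $x=2R$ and apply lemma \ref{BSlem} to each piece:
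\[
\sup_{x<R}|v(t)|\lesssim M(t,2R)^{1/3}+(P/R)^{1/2}.
\]
We may enlarge $R(t)$ so that it tends to infinity and is still $o((t/\log t)^{1/2})$. Both terms then tend to zero. \qed

\subsection{Proof of theorem \ref{sharp}}
We show that waves slightly longer than $t^{1/4}$ still follow the linear equation. Here implicit constants may depend on $\rho_0$. Let $T$ be large and $R=T^{1/4}\log^2T$. We work with $\rho^R$ on $[0,T]$, and $\zeta$, $n_2$, $m$, $Q$, $D$ refer to this solution. By corollary \ref{encor} we may take
\[
\cE=C_0R^{-4}\log T,\qquad \cE T=C_0\log^{-7}T\le1 .
\]
Also $p\lesssim R^{-5}\lesssim\cE$, so $m(t)\lesssim(\cE/t)^{1/2}$ by proposition \ref{unit}. By \eqref{monoeq} and lemma \ref{coer},
\[
\int_0^TD\,dt\lesssim m(0)+\cE\lesssim R^{-3},\qquad \int_{t/2}^tQ^2\lesssim\cE^{3/2}t^{-1/2}\quad(t\le T).
\]
Cauchy--Schwarz on dyadic intervals then gives $\int_0^TQ\,dt\lesssim\cE^{1/2}(\cE T)^{1/4}$.

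Fix a nonzero $W\in C_c^\infty(-2,-1)$ with $W\ge0$, and let $F=W+iHW$. Then $HF=-iF$, $|F^{(j)}|\lesssim\jb{x}^{-1-j}$, and $F(0)=i\gamma$ with $\gamma=HW(0)>0$. By \eqref{zeta}, $Z=\int F\zeta\,dx$ satisfies
\[
Z'=iZ+\cN[F'] .
\]
Apply lemma \ref{Nlem} to $w=\cE^{1/2}F'$ with $\delta=R^{-2}$, and integrate in time:
\begin{align*}
|Z(T)-e^{iT}Z(0)|&\lesssim R^{-2}\cE^{-1/2}\int_0^TD\,dt+\log T\int_0^TQ\,dt+\cE^{3/2}T\\
&\lesssim R^{-3}+\cE^{1/2}(\cE T)^{1/4}\log T\lesssim R^{-2}(\log T)^{-1/4}.
\end{align*}
Since $\rho_0\in L^1$,
\[
Z(0)=R^{-2}\int F(x/R)\,\rho_0\,dz=R^{-2}\big(i\gamma A+o(1)\big).
\]
Taking real parts,
\[
\int W\zeta(T)\,dx=-R^{-2}\big(\gamma A\sin T+o(1)\big).
\]
If $|\sin T|\ge1/2$ and $T$ is large, Cauchy--Schwarz and \eqref{moments} give $\int_{x<-1}n_2(T)\,dx\ge cA^2R^{-4}$. For the original solution this reads $M(T,-R)\ge cA^2/R$. Since $-R<R_0$ for large $T$, the theorem follows. \qed

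\end{document}
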